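\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{problem}[thm]{Problem}
\newtheorem{claim}{}[thm]
\newenvironment{subproof}{\begin{proof}[Subproof.]}{\end{proof}}

\DeclareMathOperator{\gf}{GF}
\DeclareMathOperator{\pos}{pos}
\newcommand{\del}{\backslash}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\st}{\mathbf{s}}
\newcommand{\gw}{\mathsf{w}}
\newcommand{\gp}{\mathsf{p}}
\newcommand{\gy}{\mathsf{y}}
\newcommand{\gv}{\mathsf{v}}

\begin{document}
\title[Fragile matroids over finite fields]{The structure of fragile matroids over finite fields}
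\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Clark, Mayhew, van Zwam, and Whittle described the strictly $\{U_{2,5},U_{3,5}\}$-fragile matroids over two particular partial fields. We prove a structure theorem for every finite field and every finite set $\cN$ of matroids. The strictly $\cN$-fragile $\gf(q)$-representable matroids are encoded by words over a finite alphabet, and are characterized by finitely many required and forbidden subsequences. The alphabet and the two lists can be computed from $q$ and $\cN$.

In particular, these matroids have bounded path width. This strengthens the Bounded Canopy Conjecture, which asserts that their branch width is bounded. The proof does not use the structure theory of graph or matroid minors.
\end{abstract}

\maketitle

\section{Introduction}

A standard route to the excluded minors for a class of representable matroids begins with the fragile members of the class. For a set $\cN$ of matroids, an \emph{$\cN$-minor} is a minor isomorphic to a member of $\cN$. A matroid $M$ is \emph{$\cN$-fragile} if there is no element $e$ for which both $M\del e$ and $M/e$ have an $\cN$-minor. It is \emph{strictly} $\cN$-fragile if it also has an $\cN$-minor itself. This paper is about the following problem.

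\begin{problem}\label{prob}
Given a finite set $\cN$ of matroids and a minor-closed class $\mathcal{M}$ of $\gf(q)$-representable matroids, describe the strictly $\cN$-fragile members of $\mathcal{M}$.
\end{problem}

Clark, Mayhew, van Zwam, and Whittle \cite{CMZW} solved it when $\cN=\{U_{2,5},U_{3,5}\}$ and $\mathcal{M}$ is the class of matroids representable over one of the partial fields $\mathbb{H}_5$ and $\mathbb{U}_2$. Apart from small cases, these matroids have path width three or arise, up to duality, by gluing at most three wheels to $U_{2,5}$. That theorem was later applied to relaxations of $\gf(4)$-representable matroids \cite{COZ} and to the excluded minors for $2$-regular matroids \cite{BOSW}. The authors of \cite{BOSW} point out that the instances of Problem \ref{prob} that are needed for dyadic and $\gf(5)$-representable matroids seem much harder. For the general case, Geelen, Gerards, and Whittle \cite{GGW07} proposed the following; see also \cite[Conjecture 1.2]{GH}.

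\begin{conj}\label{canopy}
Let $N$ be a minor of a $\gf(q)$-representable matroid $M$. If $N$ is not a minor of both $M\del e$ and $M/e$ for any $e$, then the branch width of $M$ is bounded in terms of $q$ and $|E(N)|$.
\end{conj}

Here $N$ is a fixed minor. The weaker statement in which $N$ is taken up to isomorphism is known as the \emph{Bounded Canopy Conjecture}. Mayhew, Whittle, and van Zwam proved the next result.

\begin{thm}[\cite{MWZ}]\label{mwz}
The Bounded Canopy Conjecture implies that the class of $\gf(5)$-representable matroids has finitely many excluded minors.
\end{thm}

Geelen, Gerards, and Whittle have reported a proof of Conjecture \ref{canopy} as part of their announced solution of Rota's Conjecture (see \cite{GGW14,GH}). To our knowledge that proof has not appeared.

A matroid has \emph{path width} at most $k$ if its elements can be ordered so that every initial segment is $k$-separating. A bound on path width gives a bound on branch width, but not conversely. We show that the path-like structure found in \cite{CMZW} is present in every instance of Problem \ref{prob}.

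\begin{thm}\label{pathwidth}
Let $\cN$ be a set of matroids with at most $k$ elements each. The path width of a strictly $\cN$-fragile $\gf(q)$-representable matroid is bounded by a computable function of $q$ and $k$.
\end{thm}

This covers every partial field with a homomorphism to a finite field, including $\mathbb{U}_2$, all the Hydra partial fields, and the dyadic and golden-mean partial fields. Our main result, Theorem \ref{main}, says more. Under the hypothesis of Conjecture \ref{canopy}, the elements can be ordered and given boundedly many labels so that each entry of a representation depends only on the labels and the order of its row and column. This leads to an exact finite description for every instance of Problem \ref{prob} (Corollary \ref{lists}). Together with Theorem \ref{mwz}, it also gives an independent proof of two of the announced results.

\begin{cor}\label{rota5}
Conjecture \ref{canopy} holds, and the class of $\gf(5)$-representable matroids has finitely many excluded minors.
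\end{cor}

The proof uses compactness. Our constants are computable, but we obtain no explicit estimate for them. In particular, we do not recover the value three for the classes treated in \cite{CMZW}.

Several ideas come from earlier work. The encoding is the matrix form of Petkov\v{s}ek's letter graphs \cite{Pet}. Lemma \ref{reduction} is a version of a reduction of Geelen and Hoersch \cite{GH}. The local analysis in Section \ref{setup} is related to theorems of Atminas \cite{Atm} and of Huczynska and Vatter \cite{HV}, and to the obstructions studied by Alecu and Lozin \cite{AL}. The plan of bounding width by excluding long chains of half graphs was suggested by the work of Duron, M\"ahlmann, and Toru\'nczyk \cite{DMT}. Our last two cases resemble the clique and surface cases in Kawarabayashi and Wollan's proof \cite{KW} of the unique linkage theorem of Robertson and Seymour \cite{RS}.

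Section \ref{prelim} introduces the encoding and a class of matrices that we call tight. In Section \ref{sec:main} we state the main result and reduce it to a theorem about tight matrices. Section \ref{setup} associates a graph with an infinite tight matrix, and Section \ref{finitecase} deals with the case where all components of this graph are finite. Sections \ref{moves}--\ref{balanced} rule out infinite components, and Section \ref{wrap} assembles the proof. For matroid terminology we refer to Oxley \cite{Oxley}.

\section{Preliminaries}\label{prelim}

Throughout, $\F$ is a finite field. Matrices may be infinite. The rows and columns of a matrix $A$ are its \emph{lines}, of two \emph{kinds}, and $V$ is the set of lines. We regard $A$ as a symmetric function on $V\times V$ that vanishes on pairs of the same kind. A finite matrix $A$ gives a matroid $M[I\ A]$ on $V$.

\subsection{Letters}
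An \emph{alphabet} over $\F$ is a finite set $\Sigma$ of row letters and column letters, together with a function $\pi:\Sigma^2\to\F$ that vanishes on pairs of the same kind. A \emph{description} of $A$ consists of an alphabet, a linear order $\prec$ on $V$, and a kind-preserving map $\chi:V\to\Sigma$ such that
\[
A(a,b)=\pi(\chi(a),\chi(b))\qquad\text{whenever } a\prec b.
\]
We say that $A$ \emph{has $t$ letters} if it has a description with $|\Sigma|\le t$. Conversely, a word $w$ over $\Sigma$ describes a matrix $A(w)$ whose lines are the positions of $w$, and we put $M(w)=M[I\ A(w)]$. If $w'$ is a subsequence of $w$, then $M(w')$ is isomorphic to a minor of $M(w)$.

\begin{lemma}\label{letterwidth}
If $|\Sigma|\le t$, then $M(w)$ has path width at most $t+1$.
\end{lemma}

\begin{proof}
The connectivity of an initial segment $S$ is the sum of the ranks of two submatrices of $A(w)$. One has its rows in $S$ and its columns outside $S$, so rows with the same letter are equal. In the other, columns with the same letter are equal. The sum is therefore at most $t$.
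\end{proof}

We use Higman's Lemma \cite{Hig} in the following form: in any infinite sequence of $m$-tuples of words over a finite set, some tuple is, in every coordinate, a subsequence of a later tuple.

\begin{lemma}\label{limit}
Let $\mathcal{A}$ be a class of finite matrices over $\F$, closed under isomorphism and submatrices. Suppose there is no $t$ such that every member has $t$ letters. Then there is a matrix with distinct rows and distinct columns that has no description, and whose finite submatrices all belong to $\mathcal{A}$.
\end{lemma}

\begin{proof}
Call a finite matrix \emph{$t$-minimal} if it does not have $t$ letters but all its proper submatrices do. Following \cite{Pet}, we note that such a matrix has $|\F|t+1$ letters: put one line first, with a letter of its own, and refine a description of the rest by the entries in that line. By Higman's Lemma, there are only finitely many $t$-minimal matrices up to isomorphism.

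Choose $A_n\in\mathcal{A}$ that does not have $n$ letters, and let $A$ be a non-principal ultraproduct of the $A_n$. A finite matrix occurs in $A$ if and only if it occurs in almost all $A_n$. So the finite submatrices of $A$ belong to $\mathcal{A}$, and they include a $t$-minimal matrix for every $t$. Hence $A$ has no description. Now keep one line from each class of equal rows and each class of equal columns. A description of the result would extend to $A$ by placing equal lines together.
\end{proof}

\subsection{Tight matrices}
A \emph{solution} in $A$ is a non-empty finite sequence $(a_1,\lambda_1),\dots,(a_m,\lambda_m)$ of lines and scalars such that
\[
\sum_{k}\lambda_kA(a_k,a_l)=1\quad(1\le l\le m)
\qquad\text{and}\qquad
\sum_{a_k\text{ a column}}\lambda_k=0 .
\]
Repeated lines and zero scalars are allowed. We call $A$ \emph{tight} if it has no solution. The first $m$ equations force the row scalars and the column scalars to have the same sum, so the transpose of a tight matrix is tight.

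\begin{lemma}\label{periodic}
Let $D$, $P$, $Q$ be $k\times k$ matrices over $\F$ such that $D-P$ and $D-Q$ are non-singular. For some $n$, the $n\times n$ block matrix with $D$ on the diagonal, $P$ above it, and $Q$ below it is not tight.
\end{lemma}

\begin{proof}
Put $s_0=0$, and define $s_i\in\F^k$ by $(D-P)s_i=\mathbf{1}+(D-Q)s_{i-1}$. This recursion iterates a permutation of $\F^k$, so $s_n=0$ whenever $n$ is sufficiently divisible. Give the $i$th block of columns the scalars $s_i-s_{i-1}$. These sum to zero, and $Qs_{i-1}+D(s_i-s_{i-1})+P(s_n-s_i)=\mathbf{1}$ for each $i$. The same argument for the transpose supplies the row scalars.
\end{proof}

\subsection{Polynomials}
We need the following standard fact, which is related to the Chevalley--Warning Theorem.

\begin{lemma}\label{poly}
Let $\Phi$ be a polynomial function of degree at most $d$ on an affine space over $\F$. If $\Phi$ vanishes on $d+1$ hyperplanes whose equations have independent linear parts, then $\Phi$ vanishes everywhere.
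\end{lemma}

\begin{proof}
Choose coordinates in which the hyperplanes are $y_i=0$ for $1\le i\le d+1$, and reduce $\Phi$ so that every exponent is less than $|\F|$. The reduced polynomial is divisible by $y_1\cdots y_{d+1}$, so it is zero.
\end{proof}

\section{The main result}\label{sec:main}

A minor $N$ of $M$ is \emph{uniquely obtained} if exactly one partition $(C,D)$ of $E(M)-E(N)$ satisfies $N=M/C\del D$. This is the hypothesis of Conjecture \ref{canopy}. Every $\cN$-minor of an $\cN$-fragile matroid is uniquely obtained.

\begin{thm}\label{main}
There is a computable function $t(q,k)$ with the following property. If a $\gf(q)$-representable matroid $M$ has a uniquely obtained minor with at most $k$ elements, then $M\cong M(w)$ for a word $w$ over an alphabet over $\gf(q)$ with at most $t(q,k)$ letters.
\end{thm}

\begin{cor}\label{lists}
Let $\cN$ be a finite set of matroids, and let $\mathcal{M}$ be a minor-closed class of $\gf(q)$-representable matroids. There are an alphabet $\Sigma$ over $\gf(q)$ and finite sets $\mathcal{R}$ and $\mathcal{X}$ of words over $\Sigma$ such that the following are equivalent:
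\begin{enumerate}
\item[(i)] $M$ is a strictly $\cN$-fragile member of $\mathcal{M}$;
\item[(ii)] $M\cong M(w)$ for a word $w$ over $\Sigma$ that has a subsequence in $\mathcal{R}$ and none in $\mathcal{X}$.
\end{enumerate}
If $\mathcal{M}$ consists of all $\gf(q)$-representable matroids, then $\Sigma$, $\mathcal{R}$, and $\mathcal{X}$ can be computed from $q$ and $\cN$.
\end{cor}

We derive these from a theorem about matrices.

\begin{thm}\label{tight}
For every finite field $\F$ there is an integer $t(\F)$, computable from $|\F|$, such that every finite tight matrix over $\F$ has $t(\F)$ letters.
\end{thm}

\begin{lemma}\label{reduction}
Theorem \ref{tight} implies Theorem \ref{main}.
\end{lemma}

\begin{proof}
Assume $k\ge1$, and let $N=M/C\del D$ be uniquely obtained. By uniqueness, $C$ is independent and $D$ is coindependent. So $M=M[I\ A]$ for a matrix
\[
A=\begin{pmatrix}A_0&R\\ S&B\end{pmatrix}
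\]
over $\gf(q)$, where $N=M[I\ A_0]$ and $B$ is a $C\times D$ matrix.

\begin{claim}\label{second}
There are no sets $C'\subseteq C$ and $D'\subseteq D$, not both empty, for which the corresponding submatrices $B'$, $R'$, $S'$ satisfy $B'X=S'$, $YB'=R'$, and $R'X=0$ for some matrices $X$ and $Y$.
\end{claim}

\begin{subproof}
Suppose there are. After contracting $C-C'$ and deleting $D-D'$, we may assume that $C'=C$ and $D'=D$. In $[I\ A]$, subtract $Y$ times the rows in $C$ from the other rows. This replaces $R$ by zero. It leaves the columns of $E(N)$ unchanged, because $YS=YBX=RX=0$. The columns of $B$ span those of $S$, so $M/D\del C=N$, contrary to uniqueness.
\end{subproof}

Let $\zeta$ generate $\F=\gf(q^{k^2})$ over $\gf(q)$. Number the columns $S_j$ of $S$ and the rows $R_i$ of $R$ from zero, and put $u=\sum_j\zeta^jS_j$ and $v=\sum_i\zeta^{ki}R_i$. By \ref{second} with $|C'\cup D'|=1$, no entry of $u$ or $v$ is zero. Let $\widehat B$ have entries $B_{rc}/(u_rv_c)$.

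A solution in $\widehat B$ gives sets $C'$ and $D'$, not both empty, and vectors $x$, $y$ over $\F$ with $B'x=u'$, $yB'=v'$, and $v'x=0$, where primes denote restrictions. Comparing coefficients of powers of $\zeta$ gives vectors $X_j$, $Y_i$ over $\gf(q)$ with $B'X_j=S_j'$ and $Y_iB'=R_i'$. Moreover,
\[
0=v'x=yu'=v'\sum_j\zeta^jX_j=\sum_{i,j}\zeta^{ki+j}R_i'X_j ,
\]
so every $R_i'X_j$ is zero. This contradicts \ref{second}, and hence $\widehat B$ is tight.

Take a description of $\widehat B$ with $t(\F)$ letters. Refine the letter of each row $r$ by $u_r$ and that of each column $c$ by $v_c$. These values determine the row $r$ of $S$ and the column $c$ of $R$. Giving each element of $N$ its own letter, we obtain a description of $A$ with at most $q^kt(\F)+k$ letters.
\end{proof}

\section{The setup}\label{setup}

In Sections \ref{setup}--\ref{balanced}, $A$ is a tight matrix over $\F$ with distinct rows and distinct columns, and $q=|\F|$. Our goal is to show that $A$ has a description.

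Let $\cF$ be the closure of $\{A(\cdot,b):b\in V\}$ in the compact space $\F^V$. Let $\cB$ be the Boolean algebra of subsets of $V$ generated by the set of rows, the singletons, and the sets $f^{-1}(\alpha)$ with $f\in\cF$ and $\alpha\in\F$. A \emph{germ} is an ultrafilter of $\cB$, and a germ $v$ \emph{lies in} a set $T$ if $T\in v$. The germs form a compact Hausdorff space $\Omega$, whose basic open sets consist of the germs lying in a given member of $\cB$. Each germ is a row germ or a column germ.

Every $f\in\cF$ is constant on some member of a germ $v$, and we denote this value by $f(v)$. For a germ $w$, let $f_w(a)$ be the value of $A(\cdot,a)$ at $w$. On any finite set, $f_w$ agrees with some $A(\cdot,b)$, so $f_w\in\cF$. Define
\[
\ip vw=f_w(v)\qquad\text{and}\qquad\Delta(v,w)=\ip vw-\ip wv .
\]
Thus $\ip vw$ is the entry seen on choosing first a line near $v$ and then a line near $w$. Call $v$ and $w$ \emph{adjacent} if $\Delta(v,w)\ne0$. This makes $\Omega$ a bipartite graph in which principal germs have no neighbours. If $A$ is constant on $S\times T$, where $S\in v$ and $T\in w$, then both $\ip vw$ and $\ip wv$ equal that constant.

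\begin{lemma}\label{realize}
For any germs $v_1,\dots,v_m$ there are lines $a_1,\dots,a_m$, of the same respective kinds, such that $A(a_k,a_l)=\ip{v_k}{v_l}$ whenever $k<l$.
\end{lemma}

\begin{proof}
Choose the $a_l$ in turn, so that $f_{v_j}(a_l)=\ip{v_l}{v_j}$ for all $j$, and $A(a_k,a_l)=f_{v_l}(a_k)$ for all $k<l$. These conditions hold on a member of $v_l$.
\end{proof}

\begin{lemma}\label{singular}
Let $g_1,\dots,g_k$ be row germs and $h_1,\dots,h_k$ be column germs, not necessarily distinct. There are sets $S_i\in g_i$ and $T_j\in h_j$ such that, for all $r_i\in S_i$ and $c_j\in T_j$, at least one of the matrices
\[
\bigl(A(r_i,c_j)-\ip{g_i}{h_j}\bigr)_{i,j},\qquad
\bigl(A(r_i,c_j)-\ip{h_j}{g_i}\bigr)_{i,j}
\]
is singular.
\end{lemma}

\begin{proof}
Suppose not. Then the set of tuples $(r_1,\dots,r_k,c_1,\dots,c_k)$ for which both are non-singular carries an ultrafilter along which each coordinate converges to the corresponding germ. Almost all tuples give the same matrix $D=(A(r_i,c_j))$. Choose a sequence of such tuples, imposing on each coordinate the conditions in the previous proof with respect to all the given germs and all lines of earlier tuples. The chosen lines form the block matrix of Lemma \ref{periodic}, with $P=(\ip{g_i}{h_j})$ and $Q=(\ip{h_j}{g_i})$. So $A$ is not tight.
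\end{proof}

By the case $k=1$, non-adjacent germs $v$ and $w$ have members $S$ and $T$ with $A$ constant on $S\times T$. Hence adjacency is a closed relation. Compactness also gives the following.
\begin{equation}\label{agree}
\parbox{0.85\textwidth}{If $Z\in\cB$ and no neighbour of $g$ lies in $Z$, then there is $T\in g$ such that $A(a,b)=f_g(b)$ for all $a\in T$ and $b\in Z$.}
\end{equation}
Taking $Z=V$ shows that a germ with no neighbours is principal.

\begin{lemma}\label{chain}
Every non-principal germ $g$ has a member $T$, consisting of lines of one kind, that can be linearly ordered with no greatest element so that:
\begin{enumerate}
\item[(i)] for each $b\in V$, the set $\{a\in T:A(a,b)\neq f_g(b)\}$ is an initial segment; and
\item[(ii)] the subsets of $T$ in $\cB$ are the finite unions of intervals, and such a set belongs to $g$ if and only if it contains a non-empty final segment.
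\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $g$ is a row germ. For a row $a$, put $D(a)=\{c:A(a,c)\ne f_g(c)\}$. Given column germs $h$ and $h'$, choose a set $T\in g$ of rows and sets $S\in h$, $S'\in h'$ that satisfy Lemma \ref{singular} for the lists $(g;h)$, $(g;h')$, and $(g,g;h,h')$, with $f_g$ constant on $S$ and on $S'$. If $a\in T$ and $c\in S$, then $A(a,c)$ equals $\ip gh$ when $c\in D(a)$, and equals $\ip hg$ otherwise. The same holds for $S'$ and $h'$. There are no $a,a'\in T$, $c\in S$, and $c'\in S'$ with $c\in D(a)-D(a')$ and $c'\in D(a')-D(a)$, since the two matrices in Lemma \ref{singular} would then be a non-singular antidiagonal matrix and a non-singular diagonal matrix.

By compactness, finitely many of the sets $S\times S'$ cover all pairs of columns. Let $T$ now be the intersection of the corresponding sets of rows. The sets $D(a)$, for $a\in T$, form a chain, and $A(a,c)$ takes one value on all $a\in T$ with $c\in D(a)$. Since rows are distinct, $D(a)$ determines $a$. Discard the row with $D(a)=\emptyset$, if there is one, and order $T$ by reverse inclusion of the sets $D(a)$. Then (i) holds. If $c\in D(a)$, then $\{a'\in T:c\notin D(a')\}$ belongs to $g$ and lies above $a$. So $T$ has no greatest element, and every non-empty final segment contains a member of $g$.

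Each function $A(\cdot,b)$ changes value at most once along $T$, so the same is true of each $f\in\cF$. Hence each member of $\cB$ meets $T$ in a finite union of intervals. Conversely, let $J$ be a proper non-empty initial segment. For $a\in J$ and $a'\in T-J$, the set $\{f\in\cF:f(a)\ne f(a')\}$ is closed and non-empty, and it shrinks as $a$ and $a'$ approach each other. Some $f$ belongs to all these sets, and therefore $J\in\cB$. Finally, a finite union of intervals contains or avoids a non-empty final segment. This proves (ii).
\end{proof}

Let $K$ be a finite set of at least two germs that induces a connected subgraph. A \emph{chart} for $K$ consists of disjoint sets $T_g\in g$, for $g\in K$, and a linear order $\prec$ on their union $U$, such that:
\begin{enumerate}
\item[(C1)] $f_h$ is constant on $T_g$ for all $g,h\in K$, and $A(a,b)=\ip gh$ whenever $a\in T_g$, $b\in T_h$, and $a\prec b$;
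\item[(C2)] each $T_g$ is cofinal in $U$ and satisfies Lemma \ref{chain} under $\prec$; and
\item[(C3)] if $K$ contains all neighbours of $g$, then $A(a,b)=f_g(b)$ for all $a\in T_g$ and $b\notin U$.
\end{enumerate}

\begin{lemma}\label{chart}
Every such $K$ has a chart, and each $T_g$ can be taken inside a prescribed member of $g$.
\end{lemma}

\begin{proof}
Let each $T_g$ be a final segment of the set given by Lemma \ref{chain}. Take these sets small enough that they are disjoint, lie inside the prescribed sets, satisfy the first part of (C1), and satisfy Lemma \ref{singular} for all lists from $K$ with $k\le|K|$. For adjacent $g,h\in K$, and $a\in T_g$ and $b\in T_h$, draw an arc $a\to b$ if $A(a,b)=\ip gh$. By the case $k=1$, exactly one of $a\to b$ and $b\to a$ is present. If $g$ and $h$ are not adjacent, then $A$ equals $\ip gh$ throughout $T_g\times T_h$.

Suppose there is a directed cycle, and take a shortest one, of length $2k$. It has no chords. If $k\geq3$, then no two of its vertices belong to the same $T_g$, as they would have the same neighbours. Thus $k\le|K|$. For the lines of this cycle, each matrix in Lemma \ref{singular} has exactly one non-zero entry in every row and column, a contradiction.

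If $a<a'$ in $T_g$ and $a'\to b$, then $a\to b$ by Lemma \ref{chain}(i). So the digraph remains acyclic when we add the orders of the sets $T_g$. Let $\prec$ be a linear extension; then (C1) holds. If $a\in T_g$ and $h\in K$ is adjacent to $g$, then $f_h(a)=\ip gh$, so $a\to b$ for some $b\in T_h$. As $K$ is connected, (C2) follows.

Finally, apply \eqref{agree} with $Z=V-U$ to each $g$ whose neighbours all belong to $K$. Replace $U$ by a non-empty final segment whose intersection with each such $T_g$ lies in the resulting set. The discarded lines precede all remaining ones, so (C1) shows that they too satisfy (C3).
\end{proof}

Fix a chart, and let $v$ be a non-principal germ lying in $U$. Write $\bar v$ for the $g\in K$ with $T_g\in v$. By (C2), all initial segments of $U$ belong to $\cB$. Those that belong to $v$ determine its \emph{position}: we write $\pos(v)<\pos(w)$ if some initial segment belongs to $v$ but not to $w$. Let $J$ be the set of $a\in U$ with $\{b:b\succ a\}\in v$. If $J\in v$, then $v$ contains $\{b\in J:b\succ a\}$ for every $a\in J$, and we say that $v$ \emph{rises}. Otherwise $v$ contains $\{b\in U-J:b\prec a\}$ for every $a\in U-J$, and $v$ \emph{falls}. Germs with the same position rise or fall together.

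\begin{lemma}\label{entries}
Let $v$ and $w$ be non-principal germs, with $v$ lying in $U$.
\begin{enumerate}
\item[(i)] If $w$ lies in $U$ and $\pos(v)<\pos(w)$, then $\ip vw=\ip wv=\ip{\bar v}{\bar w}$.
\item[(ii)] If $w$ lies in $U$ and $\pos(v)=\pos(w)$, then $\ip vw$ equals $\ip{\bar v}{\bar w}$ if they rise and $\ip{\bar w}{\bar v}$ if they fall. If also $\bar v=\bar w$, then $v=w$.
\item[(iii)] If $w$ does not lie in $U$ and $K$ contains all neighbours of $\bar v$, then $\ip vw=\ip wv=\ip w{\bar v}$.
\end{enumerate}
In particular, if both lie in $U$, then $v$ and $w$ are adjacent exactly when they have the same position and $\bar v$ is adjacent to $\bar w$.
\end{lemma}

\begin{proof}
In (i) and (iii), $A$ takes the stated value on the product of a member of $v$ and a member of $w$, by (C1) and (C3) respectively. In (ii), the line chosen second comes later in $\prec$ if the germs rise, and earlier if they fall, so (C1) applies. By Lemma \ref{chain}(ii), $v$ is determined by $\bar v$ and its position.
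\end{proof}

If $v$ rises, put $v^\uparrow(w)=\ip wv$ and $v^\downarrow(w)=\ip vw$. If $v$ falls, interchange these definitions. When $K$ contains all neighbours of $\bar v$, Lemma \ref{entries} says that
\begin{equation}\label{updown}
\begin{aligned}
v^\uparrow(w)&=\ip w{\bar v}+\Delta(\bar v,\bar w)\,\mathbf{1}_{\pos(w)>\pos(v)},\\
v^\downarrow(w)&=\ip w{\bar v}+\Delta(\bar v,\bar w)\,\mathbf{1}_{\pos(w)\ge\pos(v)},
\end{aligned}
\end{equation}
where the last terms are omitted if $w$ does not lie in $U$.

Let $\cL\subseteq\Omega^{\mathbb{Z}}$ be the set of two-way infinite induced paths.

\begin{lemma}\label{locallyfinite}
Every germ has finitely many neighbours. The set $\cL$ is closed, and it is non-empty if the graph $\Omega$ has an infinite component.
\end{lemma}

\begin{proof}
Fix a germ $g$. A germ $h$ not adjacent to $g$ has a member in which no neighbour of $g$ lies. If $h$ is adjacent to $g$, then, in a chart for $\{g,h\}$, Lemma \ref{entries} shows that $h$ is the only neighbour of $g$ lying in $T_h$. By compactness, $g$ has finitely many neighbours.

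Let $(g_1,\dots,g_m)$, with $m\ge2$, be a limit of induced paths. It is a walk, so its vertex set has a chart. Take an induced path $(v_1,\dots,v_m)$ with $\bar v_i=g_i$. Its vertices have a common position. By Lemma \ref{entries}, if $g_i$ and $g_j$ are equal or adjacent, then so are $v_i$ and $v_j$, respectively. Hence the walk is an induced path, and $\cL$ is closed. An infinite component has arbitrarily long induced paths, so compactness gives a member of $\cL$.
\end{proof}

\section{Finite case}\label{finitecase}

\begin{lemma}\label{finite}
If every component of the graph $\Omega$ is finite, then $A$ has a description.
\end{lemma}

\begin{proof}
Take a chart for each component with at least two germs. Any other component consists of a principal germ $g$, and for it we let $U=T_g$ be a singleton. By compactness, finitely many of these sets $U_1,\dots,U_m$, belonging to components $K_1,\dots,K_m$, cover $V$. Put $V_i=U_i-(U_1\cup\dots\cup U_{i-1})$. List $V_1,\dots,V_m$ in turn, each in the order of its chart. Let the letter of $a\in V_i$ record $i$, the germ $g\in K_i$ with $a\in T_g$, and the values $f_h(a)$ for all $h\in K_1\cup\dots\cup K_m$. Entries within $V_i$ are given by (C1). If $b\in V_j$ with $j>i$, then $b\notin U_i$, so $A(a,b)=f_g(b)$ by (C3).
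\end{proof}

\section{Moves along a path}\label{moves}

We now develop a way to build solutions from long induced paths.

\subsection{Boards and states}
A \emph{board} is a finite set of row symbols and column symbols, with a function $[v,w]\in\F$ that vanishes on pairs of the same kind. As before, put $\Delta(v,w)=[v,w]-[w,v]$, and call two symbols adjacent if this is non-zero. A sequence $v_1,\dots,v_m$ of symbols is \emph{realizable} if $A$ has lines $a_1,\dots,a_m$, of the same respective kinds, with $A(a_k,a_l)=[v_k,v_l]$ for $k<l$. By Lemma \ref{realize}, a finite set of germs with $[v,w]=\ip vw$ is a board on which every sequence is realizable.

Consider a board with an induced path $r_1,c_1,r_2,\dots,c_{n-1},r_n$, where the $r_i$ are rows. The other symbols are \emph{auxiliary}. Choose non-zero scalars $\mu_v$ so that, after replacing each $[v,w]$ by $\mu_v\mu_w[v,w]$, we have
\[
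\Delta(r_i,c_i)=1\qquad\text{and}\qquad\Delta(r_{i+1},c_i)=-1 .
\]
We use the rescaled function from now on, except that realizability refers to the original one.

Given scalars $u_w$ for the path symbols $w$, assign to every symbol $v$ the initial value $z_v=-\mu_v+\sum_wu_w[v,w]$. A \emph{move} at $v$, by any \emph{amount} $\lambda\in\F$, is permitted when $z_v=0$, and it adds $\lambda\Delta(v,w)$ to every $z_w$. It leaves $z_v$ unchanged, so it can be undone. Suppose that the amounts in a sequence of moves $(v_k,\lambda_k)$ total $u_w$ at each path symbol $w$, and total zero at each auxiliary symbol. Then the condition for the $l$th move reads
\[
\sum_{k<l}\lambda_k[v_k,v_l]+\sum_{k>l}\lambda_k[v_l,v_k]=\mu_{v_l}.
\]
So if the sequence is non-empty and realized by lines $a_k$, and $\sum_j\mu_{c_j}u_{c_j}=0$, then the pairs $(a_k,\mu_{v_k}\lambda_k)$ form a solution in $A$.

We think of $r_i$ as \emph{slot} $i$. It has a \emph{charge} $x_i=z_{r_i}$, and is \emph{empty} if $x_i=0$. It also has a \emph{colour} $\varphi_i\in\F$. Initially $\varphi_i-\varphi_{i+1}=z_{c_i}$, and a move at $r_i$ by $\lambda$ adds $\lambda$ to $\varphi_i$. The equation $\varphi_i-\varphi_{i+1}=z_{c_i}$ persists, apart from the contribution of any auxiliary row adjacent to $c_i$ whose running total is non-zero. We call $(x,\varphi)$ the \emph{state}. In the absence of such contributions, the moves at path symbols are as follows: an empty slot can be recoloured, and charge can be transferred between consecutive slots of equal colour.

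Let $G$ be the free product of $q$ copies of the additive group of $\F$, indexed by the colours. Write $\tau_\alpha(s)$ for the element $s$ of copy $\alpha$, and call it a \emph{token} of colour $\alpha$ and charge $s$. Charge extends to a homomorphism $G\to\F$. The \emph{length} of an element of $G$ is the least number of tokens whose product it is. The \emph{word} of a state is $\tau_{\varphi_1}(x_1)\cdots\tau_{\varphi_n}(x_n)\in G$, and the word of an interval of slots is defined in the same way.

\begin{lemma}\label{words}
If two states agree outside an interval of slots and have the same word on it, then they are joined by moves at path symbols within that interval.
\end{lemma}

\begin{proof}
A token can be shifted to a neighbouring empty slot, and neighbouring tokens of equal colour can be merged. So each state leads to the one in which the reduced form of the word occupies the first slots of the interval, and its other slots are empty with colour $0$.
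\end{proof}

\subsection{Admissible pairs}
An \emph{end} is a member of $E=\{1,\dots,n\}\times\{-,+\}$, and a \emph{run} is a set of consecutive ends with the same sign. Define vectors in $\F^{n-1}$ by
\[
\rho_{i,-}=([r_i,c_j])_j\qquad\text{and}\qquad\rho_{i,+}=([c_j,r_i])_j .
\]
Let $W\subseteq\F^E$ consist of the vectors $\xi=(\rho_e\cdot y)_{e\in E}$ with $y\in\F^{n-1}$. We have $\xi_{i,+}-\xi_{i,-}=y_{i-1}-y_i$, where $y_0=y_n=0$. So $\xi$ determines $y$, the space $W$ has dimension $n-1$, and $\omega(\xi)=\sum_j\mu_{c_j}y_j$ is a linear functional on $W$. Orthogonal complements in $\F^E$ are taken with respect to the form $\sum_i(\xi_{i,+}\eta_{i,+}-\xi_{i,-}\eta_{i,-})$.

Fix an initial state $(x^0,\varphi^0)$ for $u=0$, and call it the \emph{base state}. Its charges are non-zero and consecutive colours differ, so its word has length $n$. If $\xi\in W$, $\omega(\xi)=0$, and $\eta\in W^\perp$, then the states
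\[
\st^-=(x^0+\xi_{\cdot,-},\ \varphi^0+\eta_{\cdot,-})\qquad\text{and}\qquad
\st^+=(x^0+\xi_{\cdot,+},\ \varphi^0+\eta_{\cdot,+})
\]
form an \emph{admissible pair}. With this pair we associate $u_{c_j}=y_j$ and $u_{r_i}=\eta_{i,+}-\eta_{i,-}$. Since $\eta\in W^\perp$,
\[
\sum_iu_{r_i}[c_j,r_i]=\sum_i\eta_{i,-}\Delta(r_i,c_j)=\eta_{j,-}-\eta_{j+1,-}.
\]
Hence $\st^-$ is an initial state for $u$. The vector $u$ also fixes the initial values of $z$ at the auxiliary symbols.

\begin{lemma}\label{nojoin}
Let $(\st^-,\st^+)$ be an admissible pair in which the word of $\st^-$ has length less than $n$. No realizable sequence of moves with total zero at each auxiliary symbol leads from $\st^-$ to $\st^+$.
\end{lemma}

\begin{proof}
The totals of such a sequence at the path symbols are determined by the difference of the two states, so they are given by $u$. The hypothesis on the length shows that $u\neq0$. Thus the sequence is non-empty, and it yields a solution in $A$.
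\end{proof}

\begin{lemma}\label{short}
Partition $E$ into at most four runs. There is an admissible pair whose two words are equal in $G/[G,G]$, and for which the words on the runs have total length at most $q^3+4$.
\end{lemma}

\begin{proof}
Two words are equal in $G/[G,G]$ when they have the same total charge $\sum_ix_i(1-(\varphi_i-\alpha)^{q-1})$ in each colour $\alpha$. Write these $q$ equations, and the equation $\omega(\xi)=0$, in the form $F=0$. Their common solutions in $W\times W^\perp$ are the points where $\Phi=\prod_F(1-F^{q-1})$ is non-zero. The degree of $\Phi$ is at most $q^3$, and $\Phi(0,0)=1$.

A \emph{stage} consists of affine subspaces $X\subseteq W$ and $Y\subseteq W^\perp$, with $\Phi$ not identically zero on $X\times Y$, and a list of \emph{blocks} for each run. Each block $j$ carries the sign of its run, an affine function $x_j$ on $X$, and an affine function $\varphi_j$ on $Y$. If there are $b$ blocks in all, we require that:
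\begin{enumerate}
\item[(a)] at each point of $X\times Y$, the word on each run is the product of $\tau_{\varphi_j}(x_j)$ over its blocks; and
\item[(b)] the images of $X$ and $Y$ in $\F^b$, under $(x_j)$ and $(\varphi_j)$, are translates of subspaces that are orthogonal complements for the signed form.
\end{enumerate}
There is a stage with $X=W$, $Y=W^\perp$, and one block for each end. Choose a stage with $b$ minimum.

Consider two operations. The first restricts $X$ to $x_j=0$ and drops block $j$. The second restricts $Y$ to $\varphi_j=\varphi_{j+1}$, for consecutive blocks of one run, and merges these into a block of charge $x_j+x_{j+1}$. Provided the restricted space is non-empty, each operation preserves (a). It also preserves (b), since it replaces one subspace by its image under a linear map and the other by its preimage under the adjoint. By minimality, $\Phi$ vanishes on all the sets $x_j=0$ and $\varphi_j=\varphi_{j+1}$. By (b), the linear parts of these equations span a space of dimension at least $b-4$. Lemma \ref{poly} gives $b\le q^3+4$. Any point of $X\times Y$ with $\Phi\ne0$ now gives the required pair.
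\end{proof}

The proofs of Lemmas \ref{swap} and \ref{unbal} start from the short words given by Lemma \ref{short}. In each proof only finitely many words and parameter values can occur, independently of $n$, and for each possibility we prescribe finitely many changes of word. By Lemma \ref{words}, each change needs only boundedly many slots on either side of the place where it is made. We choose the path long enough, in advance, to provide this room.

\begin{lemma}\label{swap}
Let $(p_i)\in\cL$, let $a'$ be a neighbour of $p_0$ that is not on this path, and let $b'$ be a germ. If neither $a'$ nor $b'$ is adjacent to any $p_i$ with $i<0$, then
\[
\Delta(p_1,p_2)\Delta(a',b')=\Delta(p_1,b')\Delta(a',p_2).
\]
\end{lemma}

\begin{proof}
Put $a=p_1$ and $b=p_2$, and suppose that $\Delta[\{a,a'\},\{b,b'\}]$ is non-singular. By transposing, assume that $p_0$ is a row germ. Then so is $b'$, and $b'\ne p_i$ for $i\le2$. Form a board from $a'$, $b'$, and a long subpath in which $p_0=r_k$, $a=c_k$, and $b=r_{k+1}$. Let $Z$ be an interval of slots that begins at slot $k$ and contains $b$, every slot equal to $b'$ or adjacent to $a'$, and both slots beside each $c_j$ adjacent to $b'$. By Lemma \ref{locallyfinite}, we can fix $Z$ before choosing the subpath. Take a pair $(\st^-,\st^+)$ from Lemma \ref{short}, with words $\gw^-$ and $\gw^+$. We will join these states, contradicting Lemma \ref{nojoin}.

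Shift the tokens of $\st^-$ to the leftmost slots, and then make the following \emph{opening moves}. Recolour the empty slot $k$ so that $z_a=0$, move at $a$, and shift the token created in slot $k$ to slot $k-2$. Recolour slot $k$ so that $z_{a'}=0$, move at $a'$, and shift the token created in slot $k$ to slot $k-1$. By non-singularity, the two amounts can be chosen so that now $z_b=z_{b'}=0$. Let $\st$ be the resulting state, $\gy$ its word on $Z$, and $\sigma$ its total charge to the left of $Z$.

Call a state \emph{ready} if it agrees with $\st$ on $Z$ and has total charge $\sigma$ to the left of $Z$. If a ready state is reached from $\st$ with total zero at $a'$, then the total at each $c_j$ within $Z$ is also zero, so again $z_b=z_{b'}=0$.

\begin{claim}\label{transpose}
From $\st$ onwards, we can change any word $\gp\,\tau_\alpha(s)\tau_\beta(t)\,\gp'$ into $\gp\,\tau_\beta(t)\tau_\alpha(s)\,\gp'$ by moves with total zero at each auxiliary symbol.
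\end{claim}

\begin{subproof}
Suppose first that $\gp\,\tau_\alpha(s)\tau_\beta(t)$ has charge $\sigma$. Pass to a ready state with these tokens to the left of $Z$ and $\gy^{-1}\gp'$ to its right. By non-singularity, moves at $b$ and $b'$ can arrange that $z_a=0$ when slot $k$ has colour $\beta$, and that $z_{a'}=0$ when it has colour $\alpha$. These two moves do not affect any $c_j$ with $j<k$.

Bring $\tau_\beta(t)$ into slot $k$ and remove its charge by a move at $a$. Bring in $\tau_\alpha(s)$ and remove its charge by a move at $a'$. Give slot $k$ colour $\beta$ and undo the move at $a$; the token $\tau_\beta(t)$ reappears, and we shift it to the left. Recover $\tau_\alpha(s)$ in the same way by undoing the move at $a'$. Now $z_b=z_{b'}=0$ again, and we undo the moves at $b$ and $b'$. The two tokens have been exchanged.

In general, choose $d$ so that $\gp\,\tau_\alpha(s)\tau_\beta(t+d)$ has charge $\sigma$. Two exchanges of the above kind give
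\begin{align*}
\gp\,\tau_\alpha(s)\tau_\beta(t+d)\tau_\beta(-d)\,\gp'
&\longrightarrow\gp\,\tau_\beta(t)\tau_\beta(d)\tau_\alpha(s)\tau_\beta(-d)\,\gp'\\
&\longrightarrow\gp\,\tau_\beta(t)\tau_\alpha(s)\,\gp'.\qedhere
\end{align*}
\end{subproof}

Since $\gw^-$ and $\gw^+$ are equal in $G/[G,G]$, we can use \ref{transpose} to reach a state that differs from $\st$ only in having $\gw^+$ instead of $\gw^-$ in the leftmost slots. At every symbol used in the opening moves, $z$ now has the same value as it had in $\st$. So we can undo those moves. This leaves the word $\gw^+$, with total zero at each auxiliary symbol, and Lemma \ref{words} takes us to $\st^+$.
\end{proof}

\subsection{Levels and passes}
Let $\Omega'$ be the set of germs that occur on members of $\cL$. It is closed, by Lemma \ref{locallyfinite}.

\begin{lemma}\label{levels}
Each component of the subgraph induced on $\Omega'$ has a partition into finite non-empty sets $L_i$, for $i\in\mathbb{Z}$, such that two of its germs are adjacent exactly when they belong to consecutive sets. Each matrix $\Delta[L_i,L_{i+1}]$ has rank one.
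\end{lemma}

\begin{proof}
Let $P=(p_i)\in\cL$. Suppose that $p_0$ is the first neighbour on $P$ of a germ $v\notin P$. Lemma \ref{swap}, with $a'=v$ and $b'=p_j$, shows that $v$ is not adjacent to $p_j$ for $j>2$. So the neighbours on $P$ of any germ are contained in some set $\{p_{i-1},p_{i+1}\}$.

Next let $v\notin P$ be adjacent to $p_{-1}$ and $p_1$, and let $b'$ be any germ. After reversing $P$ if necessary, $b'$ has no neighbour $p_i$ with $i<-1$. Lemma \ref{swap}, applied at $p_{-1}$, gives
\begin{equation}\label{twins}
\Delta(p_0,p_1)\Delta(v,b')=\Delta(p_0,b')\Delta(v,p_1).
\end{equation}
Hence $v$ and $p_0$ have the same neighbours.

Finally, suppose that $p_0$ is the only neighbour on $P$ of a germ $v$. By Lemma \ref{swap} in both directions, each neighbour of $v$ is adjacent to some $p_i$ with $i<0$ and to some $p_i$ with $i>0$. It is therefore adjacent to $p_{-1}$ and $p_1$, and has the same neighbours as $p_0$. Distinct vertices of a member of $\cL$ never have the same neighbours, so $v\notin\Omega'$.

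Let $L_i$ be the set of germs with the same neighbours as $p_i$. This set is finite, and it is contained in $\Omega'$ because each member can replace $p_i$ in $P$. We have shown that the neighbours of $p_i$ in $\Omega'$ are exactly the members of $L_{i-1}\cup L_{i+1}$. The statement about rank follows from \eqref{twins} with $b'\in L_1$.
\end{proof}

We call the sets $L_i$ \emph{levels}. The level $L_i$ is \emph{balanced} if $\Delta[L_i,L_{i-1}\cup L_{i+1}]$ has rank one. By Lemma \ref{levels}, if $L_0$ is unbalanced and $g_i\in L_i$ for $|i|\le1$, then $\Delta[\{g_0,g'\},\{g_{-1},g_1\}]$ is non-singular for some $g'\in L_0$.

For $\ell\geq1$, let $K$ consist of the levels $L_i$ with $|i|\le\ell+1$ and all their neighbours in $\Omega$. An \emph{$\ell$-chart at $L_0$} is a chart for $K$ in which no germ of $\Omega'$ lies in $T_g$ for any $g\in K-\Omega'$. One exists because $\Omega'$ is closed. A germ $v\in\Omega'$ lying in $U$ has \emph{height} $i$ if $\bar v\in L_i$. A \emph{pass} of $P\in\cL$ is a subpath $(v_{-\ell},\dots,v_\ell)$, traversed in either direction, in which each $v_i$ has height $i$.

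\begin{lemma}\label{passes}
Every vertex of $P$ with height between $-\ell$ and $\ell$ is on a pass. The vertices of a pass have a common position. Distinct passes have distinct positions, and so are disjoint.
\end{lemma}

\begin{proof}
Let $v\in\Omega'$ have height $i$, where $|i|\le\ell+1$. By Lemma \ref{entries}, its neighbours in $\Omega'$ are exactly the germs of height $i\pm1$ with the same position as $v$. Thus two vertices of $P$ cannot share both a position and such a height, as they would have the same neighbours on $P$. In particular, if $v$ is on $P$ and $|i|\le\ell$, then its two neighbours on $P$ have different heights. All three statements follow.
\end{proof}

\section{Unbalanced case}\label{unbalanced}

Say that $P\in\cL$ \emph{approaches} a level $L_0$ if the topological closure of its vertex set meets $L_{-1}\cup L_1$. The level need not be in the component that contains $P$.

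\begin{lemma}\label{unbal}
If $P\in\cL$ meets an unbalanced level of column germs, then $P$ does not approach an unbalanced level of row germs.
\end{lemma}

\begin{proof}
Let $c$ be a vertex of $P$ in an unbalanced column level. Choose $c'$ in that level so that $\Delta$ is non-singular between $\{c,c'\}$ and the two neighbours of $c$ on $P$. Suppose that $P$ approaches an unbalanced row level $L_0$. Take an $\ell$-chart at $L_0$, with $\ell$ even and large in terms of $q$. Some vertex of $P$ has height $\pm1$, so $P$ has a pass.

Let $P'$ be a finite subpath that begins and ends with row germs, contains a pass and at least $\ell$ vertices on each side of $c$, and contains every pass that it meets. Let $(v_i)$ be the pass in $P'$ of greatest position, and put $g_i=\bar v_i$. The \emph{window} consists of the $v_i$ with $|i|\le\ell-2$. Choose $g'\in L_0$ with $\Delta[\{g_0,g'\},\{g_{-1},g_1\}]$ non-singular.

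Let $B$ consist of $c'$ and the vertices of $P'$. Suppose that $w\in B$ lies in $U$ and that $\bar w$ is adjacent to $g_i$, where $|i|\le\ell-2$. Then $w$ is on a pass in $P'$, or $w=c'$ and its neighbours on $P'$ are on such a pass. In either case $\pos(w)\le\pos(v_i)$. So \eqref{updown} gives $v_i^\uparrow(w)=\ip w{g_i}$ for all $w\in B$ and all $v_i$ in the window.

Make $B$ a board by putting $[w,w']=\ip w{w'}$ if the $v_i$ rise, and $[w,w']=\ip{w'}w$ if they fall. Then $[w,v_i]=\ip w{g_i}$, and in particular $[v_j,v_i]=\ip{g_j}{g_i}$, for $v_i$ and $v_j$ in the window. Add a new row symbol $r'$, with
\[
[w,r']=\ip w{g'}\quad(w\in B),\qquad[r',v_i]=\ip{g'}{g_i}\quad(|i|\le\ell-2),
\]
and $[r',w]=[w,r']$ for the remaining $w$. The only neighbours of $r'$ are $v_{-1}$ and $v_1$, and $\Delta(r',v_{\pm1})=\Delta(g',g_{\pm1})$.

\begin{claim}\label{twophase}
Any sequence from $B$, followed by any sequence from the window and $r'$, is realizable.
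\end{claim}

\begin{subproof}
In the second part, replace each $v_i$ by $g_i$, and $r'$ by $g'$. If the $v_i$ fall, reverse the first part. Apply Lemma \ref{realize} to the resulting sequence of germs, and return the lines to their original order.
\end{subproof}

We use this board with the path $P'$ and the auxiliary symbols $c'$ and $r'$. Write $c=c_k$ and $v_0=r_m$. After rescaling, the choices of $c'$ and $g'$ give
\[
\Delta(r_k,c')+\Delta(r_{k+1},c')\ne0
\qquad\text{and}\qquad
\delta:=\Delta(r',c_{m-1})+\Delta(r',c_m)\ne0 .
\]
Apply Lemma \ref{short}, taking as runs all the negative ends, and the positive ends before, in, and after the window. We obtain an admissible pair $(\st^-,\st^+)$ with words $\gw^-$ and $\gw_1\gv\gw_2$, where $\gv$ is the word of $\st^+$ on the window and all four of these elements are short. The pair fixes both the initial and the final value of $z$ at every symbol.

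The value $z_{c'}$ is an affine function of $\varphi_k$ and $\varphi_{k+1}$ whose coefficients have non-zero sum. So there is a colour $\alpha_0$ such that $z_{c'}=0$ when both slots have colour $\alpha_0$. Let $H$ be the normal subgroup of $G$ generated by all commutators $[\tau_{\alpha_0}(s),\tau_\beta(t)]$.

\begin{claim}\label{central}
Moves in $B$, with total zero at $c'$, can change the word to any word congruent to it modulo $H$.
\end{claim}

\begin{subproof}
When slots $k$ and $k+1$ have colour $\alpha_0$, a move at $c'$ changes their combined charge by any desired amount. So we can bring a token of colour $\alpha_0$ to these slots and delete it. We can then shift the remaining tokens and reinsert it anywhere in the word, by the opposite move at $c'$.
\end{subproof}

\begin{claim}\label{commutator}
Starting from $\st^+$, moves in the window and at $r'$, with total zero at $r'$, can change any word $\gp\gp'$ on the window to one congruent modulo $H$ to $\gp\,[\tau_\alpha(s),\tau_\beta(t)]\,\gp'$, for any $\alpha,\beta,s,t\in\F$.
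\end{claim}

\begin{subproof}
When slot $m$ is empty, $z_{r'}$ is a constant plus $\delta\sigma$, where $\sigma$ is the charge in the window to the left of slot $m$. Let $\sigma_0$ be the value for which $z_{r'}=0$. Suppose the window has word $\gp_1\gy\gp_2$, where $\gp_1$ has charge $\sigma_0$ and $\gy$ has charge zero. Put $\gp_1\gy$ to the left of slot $m$ and $\gp_2$ to its right, and move at $r'$ by $\lambda$. A token can now travel from slot $m-1$ to slot $m+1$, and its colour increases by $\lambda\delta$ on the way. Send the tokens of $\gy$ across. Then $z_{r'}=0$ again, and we undo the move at $r'$. Thus we can add any constant to all the colours in $\gy$.

Choose $d$ so that $\gp\,\tau_\alpha(d)$ has charge $\sigma_0$, and put
\[
\gy=\tau_{\alpha_0}(-d)\,[\tau_{\alpha_0}(s),\tau_{\beta-\alpha+\alpha_0}(t)]\,\tau_{\alpha_0}(d)\in H .
\]
Write $\gp\gp'=\gp\,\tau_\alpha(d)\cdot\gy\cdot\gy^{-1}\tau_\alpha(-d)\,\gp'$, and add $\alpha-\alpha_0$ to the colours in the middle factor. The result is
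\[
\gp\,[\tau_\alpha(s),\tau_\beta(t)]\,\tau_\alpha(d)\,\gy^{-1}\tau_\alpha(-d)\,\gp',
\]
which has the required form.
\end{subproof}

The words $\gv$ and $\gw_1^{-1}\gw^-\gw_2^{-1}$ are equal in $G/[G,G]$, so they differ by a product of conjugates of commutators of tokens. By repeated use of \ref{commutator}, we can go from $\st^+$ to a state $\st$ whose word is congruent to $\gw^-$ modulo $H$. By \ref{central} and Lemma \ref{words}, we can go from $\st^-$ to $\st$ by moves in $B$. Follow these moves by the reverse of those from $\st^+$ to $\st$. The whole sequence is realizable by \ref{twophase}, contradicting Lemma \ref{nojoin}.
\end{proof}

\section{Balanced case}\label{balanced}

If all the row levels near a path are balanced, then the ends of a long subpath pair up in boundedly many intervals, like the sides of a polygon glued to form a surface. We use this to embed one subpath in another.

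\begin{lemma}\label{bal}
Every $P\in\cL$ approaches an unbalanced level of row germs.
\end{lemma}

\begin{proof}
Suppose that $P=(\dots,r_1,c_1,r_2,\dots)$ does not. For each column germ $h$ in the closure of $P$, take a $2$-chart at the level of $h$. The levels of height $\pm1$ in this chart are balanced. By compactness, we can fix finitely many of these charts so that every $c_j$ has height zero in one of them. Let $P_n$ be the board formed by $r_1,c_1,\dots,r_n$. In this proof, $O(1)$ denotes a quantity bounded independently of $n$.

\begin{claim}\label{gluing}
There are a subspace $Z\subseteq\F^{n-1}$ of dimension $O(1)$ and a partition of the ends of $P_n$ into $O(1)$ single ends and $O(1)$ pairs of runs, with the following property. In each pair, the first run is mapped to the second by an order-preserving or order-reversing bijection $e\mapsto e'$ such that $\rho_{e'}-\gamma_e\rho_e\in Z$ for non-zero scalars $\gamma_e$.
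\end{claim}

\begin{subproof}
The statement is unaffected by rescaling, so we use the original entries. Let $Z$ be spanned by the vectors $(\ip{c_j}g)_j$, where $g$ ranges over the sets $K$ of the fixed charts.

In one of these charts, list the passes that meet $P_n$ in increasing order of position. At most two of them are not contained in $P_n$. Let $(v_i)$ and $(v_i')$ be consecutive passes in the list, both contained in $P_n$, and let $i=\pm1$. The vectors $\rho_e$ of the two ends at the slot $v_i$ are the restrictions of $v_i^\uparrow$ and $v_i^\downarrow$ to $c_1,\dots,c_{n-1}$. Every such $c_j$ with $\Delta(\bar v_i,\bar c_j)\ne0$ is on a listed pass, so $\pos(c_j)>\pos(v_i)$ exactly when $\pos(c_j)\ge\pos(v_i')$. As $L_i$ is balanced, \eqref{updown} shows that $(v_i')^\downarrow$ is congruent modulo $Z$ to a non-zero multiple of $v_i^\uparrow$. Call the two corresponding ends \emph{partners}, and make this definition in every fixed chart.

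Two consecutive ends $(j,\epsilon)$ and $(j+1,\epsilon)$ belong to a pass centred at $c_j$, and they carry the same arrow there. So, with $O(1)$ exceptions, they have partners that are consecutive ends on another pass of the same chart.

Consider the graph on the $2n$ ends in which partners are joined. It has $O(1)$ isolated vertices. The vectors $\rho_e$ span $\F^{n-1}$, and those in one component span at most one dimension modulo $Z$. So there are at least $n-O(1)$ components. It follows that all but $O(1)$ ends are in components of size two; call such ends \emph{matched}.

Call two consecutive ends \emph{linked} if they are matched, but not to each other, and their mates are consecutive. All but $O(1)$ pairs of consecutive ends are linked, and the mates of linked ends are linked. The matched ends therefore fall into $O(1)$ maximal linked runs, and the matching maps these monotonically onto one another. No such run is mapped onto itself, since that would fix an end or match two linked ends to each other. These runs and the unmatched ends give the required partition.
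\end{subproof}

Let $X\subseteq\F^E$ consist of the vectors that vanish on the single ends and satisfy $\xi_{e'}=\gamma_e\xi_e$ for every matched pair. Then $\dim X\le n$. If $y$ is orthogonal to $Z$, and to $\rho_e$ for every single end $e$, then the corresponding vector of $W$ belongs to $X$. So $\dim(X\cap W)\geq n-O(1)$. Hence $X\cap W$ has codimension $O(1)$ in $X$, and $X^\perp\cap W^\perp=(X+W)^\perp$ has codimension $O(1)$ in $X^\perp$. There are therefore a constant $m$ and linear maps
\[
\Lambda_n:X\times X^\perp\to\F^m
\]
such that every $(\xi,\eta)$ in the kernel of $\Lambda_n$ gives an admissible pair for $P_n$.

For each matched pair $(e,e')$ there is a unique $\theta_e\in X\times X^\perp$, supported on $\{e,e'\}$, whose addition to the base charges and colours makes the colour at $e$ and the charge at $e'$ both zero. The \emph{weight} of this pair is the element of $\F^{m+1}$ consisting of $\Lambda_n(\theta_e)$ and the resulting charge at $e$. Its \emph{label} records its weight, the total weight of the earlier pairs along the run of $e$, and the base charges and colours at $e$ and $e'$. Each pair of runs thus gives a word of labels.

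The \emph{shape} of $P_n$ records the order of the runs and single ends of each sign, the pairing of the runs and the direction of each bijection, the base charge and colour at each single end, and the total weight of each pair of runs. There are finitely many labels and finitely many shapes. By Higman's Lemma, there are $n<n'$ such that $P_n$ and $P_{n'}$ have the same shape, and each word of labels for $P_n$ is a subsequence of the corresponding word for $P_{n'}$.

Fix these subsequences, and call the other matched pairs of $P_{n'}$ \emph{skipped}. The recorded partial sums and totals show that every maximal interval of skipped pairs has total weight zero. So the sum of $\theta_e$ over all skipped pairs is in the kernel of $\Lambda_{n'}$, and it gives an admissible pair $(\st^-,\st^+)$ for $P_{n'}$.

In a maximal skipped interval, the ends $e$ all have colour zero and their charges sum to zero, while the ends $e'$ all have charge zero. Such an interval contributes nothing to either word. The remaining ends carry the base charges and colours of $P_n$, in order. Hence both $\st^-$ and $\st^+$ have the word of the base state of $P_n$, whose length is $n<n'$. By Lemma \ref{words} they are joined by moves, contradicting Lemma \ref{nojoin}.
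\end{proof}

\section{Wrapping up}\label{wrap}

For the statements about computability we use B\"uchi's theorem \cite{Buc}: a monadic second-order sentence about words can be converted effectively into a finite automaton that accepts the same words.

\begin{proof}[Proof of Theorem \ref{tight}]
Suppose that no integer $t(\F)$ exists. Lemma \ref{limit} gives a tight matrix $A$, with distinct rows and distinct columns, that has no description. By Lemmas \ref{finite} and \ref{locallyfinite}, the set $\cL$ is non-empty. Lemma \ref{bal}, applied to the transpose of $A$, shows that there is an unbalanced level of column germs. Let $P\in\cL$ meet this level. Lemmas \ref{unbal} and \ref{bal} now contradict each other.

To compute $t(\F)$, it suffices to decide, for a given $t$, whether every finite tight matrix has $t$ letters. A minimal counterexample is $t$-minimal, so it is $A(w)$ for a word $w$ over one of the finitely many alphabets with at most $|\F|t+1$ letters. Tightness of $A(w)$ is a monadic second-order property of $w$: repeated lines in a solution can be merged, and sums in $\F$ along a word are definable. Having $t$ letters is also such a property. It says that, for some alphabet with at most $t$ letters and some labelling $\chi$, the digraph with an arc $a\to b$ whenever $A(w)(a,b)\ne\pi(\chi(b),\chi(a))$ is acyclic. So the existence of a counterexample is decidable.
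\end{proof}

Theorem \ref{main} follows by Lemma \ref{reduction}. With Lemma \ref{letterwidth} it gives Theorem \ref{pathwidth} and Conjecture \ref{canopy}, and Theorem \ref{mwz} then completes the proof of Corollary \ref{rota5}.

\begin{proof}[Proof of Corollary \ref{lists}]
Let $k$ bound the sizes of the members of $\cN$. Let $\Sigma$ be the disjoint union of all alphabets over $\gf(q)$ with at most $t(q,k)$ letters, taken up to isomorphism, with $\pi$ extended by zero. By Theorem \ref{main}, every strictly $\cN$-fragile member of $\mathcal{M}$ is isomorphic to $M(w)$ for some word $w$ over $\Sigma$.

Consider the words $w$ for which $M(w)$ has an $\cN$-minor, and the words for which $M(w)$ is not an $\cN$-fragile member of $\mathcal{M}$. Both sets are closed under inserting letters, the second because minors of $\cN$-fragile matroids are $\cN$-fragile. Let $\mathcal{R}$ and $\mathcal{X}$ be their respective sets of minimal words. These are finite by Higman's Lemma, and (i) is equivalent to (ii).

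Independence in $M(w)$ is monadic second-order definable in $w$. Hence so are having an $\cN$-minor and being $\cN$-fragile. When $\mathcal{M}$ consists of all $\gf(q)$-representable matroids, we can therefore construct automata for the finite languages $\mathcal{R}$ and $\mathcal{X}$, and list their members.
\end{proof}

\end{document}
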